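\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}{Question}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\la{\langle}
\def\ra{\rangle}
\def\pt{\partial}
\def\ep{\varepsilon}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cF{\mathcal F}
\def\cL{\mathcal L}
\def\cT{\mathcal T}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Penrose inequality for the Gauss-Bonnet-Chern mass]{The Penrose inequality for the Gauss-Bonnet-Chern mass under nonnegative $\sigma_2$-curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp Penrose inequality for the Gauss-Bonnet-Chern mass $m_2$, with its equality case, on asymptotically flat manifolds of any dimension $n\geq5$ whose scalar curvature and $\sigma_2$-curvature are nonnegative. The manifold need not be a graph, conformally flat or spin, and the topology of the horizon is not restricted.
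\end{abstract}
\maketitle

\section{Introduction}

Let $(M^n,g)$ be a smooth, connected, complete manifold with nonempty compact boundary $\Sigma$. It is asymptotically flat of order $\tau>0$ if the complement of a compact set is diffeomorphic to the exterior of a ball in $\R^n$, and in these coordinates
\begin{equation*}
|g_{ij}-\delta_{ij}|+r|\pt g_{ij}|+r^2|\pt^2g_{ij}|=O(r^{-\tau}),\qquad r=|x|.
\end{equation*}
We write $S_r$ for the coordinate spheres and $\omega=\omega_{n-1}$ for the area of the unit sphere. The mean curvature of $\Sigma$ is $H=\dv_\Sigma\nu$, where the unit normal $\nu$ points into $M$. Let $\cA(g)$ be the infimum of the areas of the closed hypersurfaces which enclose $\Sigma$. We call $\Sigma$ an area outer minimizing horizon if $H=0$ and all other enclosing hypersurfaces have larger area. In that case $\cA(g)=|\Sigma|$.

If $\tau>\frac{n-2}2$ and the scalar curvature $R$ is integrable, $M$ has an ADM mass \cite{ADM,Ba}. When $R\geq0$, the positive mass theorem \cite{SY,Wi,BW} is sharpened by the Penrose inequality
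\begin{equation*}
m_{ADM}\geq\frac12\Big(\frac{|\Sigma|}{\omega}\Big)^{\frac{n-2}{n-1}}
\end{equation*}
for area outer minimizing horizons. This is due to Huisken-Ilmanen \cite{HI} and Bray \cite{Br} for $n=3$, to Bray-Lee \cite{BL} for $n\leq7$, and to Bi-Zhu \cite{BZ} in all dimensions. Direct arguments for graphs were given by Lam \cite{Lam} and Mirandola-Vit\'orio \cite{MV}.

For metrics with slower decay, Ge-Wang-Wu \cite{GWW} built a mass from the Gauss-Bonnet curvature $L_2=P^{ijkl}R_{ijkl}$, where
\begin{equation*}
P^{ijkl}=R^{ijkl}+R^{jk}g^{il}-R^{jl}g^{ik}-R^{ik}g^{jl}+R^{il}g^{jk}+\tfrac12R(g^{ik}g^{jl}-g^{il}g^{jk}).
\end{equation*}
A similar invariant was found independently by Li-Nguyen \cite{LN1}.

\begin{defn}[\cite{GWW}]
For $n\geq5$, $\tau>\frac{n-4}3$ and $L_2\in L^1(M)$, the Gauss-Bonnet-Chern mass is
\begin{equation*}
m_2=\frac1{2(n-1)(n-2)(n-3)\omega}\lim_{r\to\infty}\int_{S_r}P^{ijkl}\pt_lg_{jk}\nu_i\,dS.
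\end{equation*}
\end{defn}

Put $\gamma=\frac{n-4}2$ and let $g_E$ be the Euclidean metric. The model space is the generalized Schwarzschild manifold
\begin{equation}\label{schw}
g_m=\Big(1+\frac m{2r^\gamma}\Big)^{4/\gamma}g_E=\frac{dw^2}{1-2mw^{-\gamma}}+w^2g_{S^{n-1}},\qquad r^\gamma\geq\frac m2>0.
\end{equation}
It has $L_2=0$ and $m_2=m^2$, and its horizon has area $\omega(2m)^{(n-1)/\gamma}$. This leads to the following problem.

\begin{ques}[\cite{GWW}]
Does an area outer minimizing horizon satisfy $m_2\geq\frac14(|\Sigma|/\omega)^{\frac{n-4}{n-1}}$ when $L_2\geq0$?
\end{ques}

The known results assume that $M$ has a special form. Ge-Wang-Wu \cite{GWW} treated graphs of codimension one. Li-Wei-Xiong \cite{LWX} and de Sousa-Gir\~ao \cite{dSG} treated graphs with flat normal bundle. In these works the horizon is a convex, or star-shaped and $3$-convex, hypersurface of $\R^n$, and the bound comes from the Alexandrov-Fenchel inequality.

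Ge-Wang-Wu \cite{GWW2} also studied conformally Euclidean exterior domains with $R\geq0$ and $L_2\geq0$. They assumed that the conformal factor is constant on a convex, or star-shaped and mean convex, horizon. Their bound involves the Euclidean area of the horizon, and they point out that it is not optimal. See Wang-Wei \cite{WW} for analogues on half-spaces, and Fang-Wei \cite{FW} for a $\sigma_2$ Penrose inequality on conformally hyperbolic $4$-discs.

We prove the sharp inequality under a purely intrinsic hypothesis. Let $A=\frac1{n-2}(Ric-\frac R{2(n-1)}g)$ be the Schouten tensor and $W$ the Weyl tensor. The $\sigma_2$-curvature of Viaclovsky \cite{Vi} is $\sigma_2=\frac12((\tr A)^2-|A|^2)$, and
\begin{equation}\label{L2}
L_2=|W|^2+8(n-2)(n-3)\sigma_2.
\end{equation}
Our hypothesis is the usual cone condition of conformal geometry,
\begin{equation}\label{cone}
R\geq0\quad\text{and}\quad\sigma_2\geq0.
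\end{equation}

\begin{thm}[Penrose inequality]\label{thm1}
Let $(M^n,g)$, $n\geq5$, be asymptotically flat of order $\tau>\frac{n-4}3$, with $L_2\in L^1(M)$. Assume \eqref{cone}, and assume $H\leq0$ on $\Sigma$. Then
\begin{equation}\label{penrose}
m_2\geq\frac14\Big(\frac{\cA(g)}{\omega}\Big)^{\frac{n-4}{n-1}}.
\end{equation}
\end{thm}

\begin{thm}[Equality case]\label{thm2}
In Theorem \ref{thm1}, let $\Sigma$ be an area outer minimizing horizon. Then equality holds in \eqref{penrose} if and only if $(M,g)$ is isometric to one of the manifolds \eqref{schw}.
\end{thm}

To our knowledge this is the first Penrose inequality for $m_2$ on general manifolds. For locally conformally flat metrics, \eqref{cone} says exactly that $R\geq0$ and $L_2\geq0$. So Theorem \ref{thm1} gives the optimal form of the area bound of \cite{GWW2} for $m_2$, with no condition on the shape of the horizon or on the conformal factor. For other metrics \eqref{cone} is stronger than $L_2\geq0$. We claim nothing under the assumption $L_2\geq0$ alone, and Theorem \ref{thm1} does not contain the results on graphs.

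The main step is an inequality for the quantity
\begin{equation}\label{mu}
\mu(g)=\lim_{\rho\to\infty}\frac1{2(n-1)\omega\,\rho^{n/2}}\int_{M_\rho}R,
\end{equation}
where $M_\rho$ is the region between $\Sigma$ and $S_\rho$. For the metric \eqref{schw} one has $\mu=m$.

\begin{thm}\label{thm3}
Let $(M^n,g)$, $n\geq5$, be asymptotically flat of any order $\tau>0$. Assume \eqref{cone} and $H\leq0$. Then the limit \eqref{mu} exists in $(0,\infty]$, and
\begin{equation*}
\mu(g)\geq\frac12\Big(\frac{\cA(g)}{\omega}\Big)^{\frac{\gamma}{n-1}}.
\end{equation*}
\end{thm}

The plan of the proof is borrowed from Bray \cite{Br}: we deform the metric conformally, and control the mass by a mass-capacity inequality. Bray obtains that inequality by doubling $M$ and applying the positive mass theorem. This is not available here, because doubling along a horizon which is not totally geodesic destroys \eqref{cone}. We use instead a divergence identity for a fully nonlinear potential of $\Sigma$. The deformation is carried out in discrete steps, and the area is followed through test functions. At the end we compare volumes, so convergence to the model is not needed. Neither the positive mass theorem nor the regularity theory of minimal hypersurfaces is used.

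Section 2 collects algebraic facts and estimates near infinity. In section 3 we prove the divergence identity and the mass-capacity inequality. Theorem \ref{thm3} is proved in section 4. In section 5 we show that $m_2\geq\mu^2$, which gives Theorem \ref{thm1}, and we then prove Theorem \ref{thm2}.

\section{Preliminaries}

We use the exponents
\begin{equation*}
\gamma=\frac{n-4}2,\qquad p=\frac{3n-4}{n-2},\qquad p'=\frac p{p-1},\qquad k=\frac{2(n-1)}\gamma.
\end{equation*}
They satisfy $3<p<n$, $p'>\frac n{n-1}$ and $(p-1)(\gamma+1)=n-1$. After decreasing $\tau$ we may assume $\tau<\gamma$. We put $J=\tr A=\frac R{2(n-1)}$.

Let $\cF$ be the set of compactly supported Lipschitz functions $f:M\to[0,1]$ with $f=1$ on $\Sigma$. By the coarea formula, $\cA(g)=\inf_{\cF}\int_M|\nabla f|$. We write
\begin{equation*}
e_g(f)=\int_M|\nabla f|-\cA(g)\geq0.
\end{equation*}
The $L^1$ Sobolev and trace inequalities on $M$ show that $\cA(g)>0$ and
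\begin{equation}\label{sob}
\int_Mf^{p'}\leq\int_Mf^{\frac n{n-1}}\leq C\Big(\int_M|\nabla f|\Big)^{\frac n{n-1}},\qquad f\in\cF.
\end{equation}

For symmetric $2$-tensors $B,B'$ set
\begin{equation*}
T_B=(\tr B)g-B,\qquad[B,B']=\la T_B,B'\ra=\tr B\tr B'-\la B,B'\ra.
\end{equation*}
The form $[\cdot,\cdot]$ is Lorentzian, and its closed future cone is
\begin{equation*}
\Gamma=\{B:\ |B|\leq\tr B\}.
\end{equation*}
This cone depends only on the conformal class of $g$, and \eqref{cone} means that $A\in\Gamma$. For $B\in\Gamma$ and any $B'$ we have $[B,B']^2\geq[B,B][B',B']$. For $B,B'\in\Gamma$ we have $[B,B']\geq0$; if equality holds and $B\neq0$, then $B'$ is a nonnegative multiple of $B$. The cone contains all nonnegative tensors. Hence $T_B\geq0$ on $\Gamma$, and $T_B>0$ in its interior. By the Bianchi identity, $\dv T_A=0$.

For a vector $\xi$ let
\begin{equation*}
Q(\xi)=|\xi|^2g-\tfrac n2\,\xi\otimes\xi.
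\end{equation*}
Then $Q(\xi)\in\Gamma$, $[Q(\xi),Q(\xi)]=0$, and
\begin{equation}\label{TQ}
T_{Q(\xi)}=\tfrac{n-2}2\big(|\xi|^2g+(p-2)\xi\otimes\xi\big),\qquad T_{Q(\xi)}\xi=(n-1)|\xi|^2\xi.
\end{equation}
From \eqref{TQ} and $Ric=(n-2)A+Jg$ we get
\begin{align}
Ric(\xi,\xi)&=[A,Q(\xi)]-\gamma T_A(\xi,\xi),\label{ric}\\
(n-1)\dv(|\nabla u|^2\nabla u)&=3[\nabla^2u,Q(\nabla u)]-\gamma T_{\nabla^2u}(\nabla u,\nabla u).\label{four}
\end{align}
The Schouten tensor of $\tilde g=u^{4/\gamma}g$ is
\begin{equation}\label{conf}
\tilde A=A+\frac2{\gamma u}\cB[u],\qquad\cB[u]=-\nabla^2u-\frac{Q(\nabla u)}{\gamma u}.
\end{equation}

\begin{lem}\label{lem-glue}
Let $\Phi>0$ be smooth on $(0,\infty)^2$, concave, nondecreasing in each variable, and homogeneous of degree one. For positive functions $u_1,u_2$,
\begin{equation*}
\cB[\Phi(u_1,u_2)]-\Phi_1\cB[u_1]-\Phi_2\cB[u_2]\in\Gamma.
\end{equation*}
\end{lem}
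\begin{proof}
Since $\Phi=\Phi_1u_1+\Phi_2u_2$ and $Q$ is quadratic, this tensor equals
\begin{equation*}
-\sum_{a,b}\Phi_{ab}\,du_a\otimes du_b+\frac{\Phi_1\Phi_2u_1u_2}{\gamma\Phi}\,Q(\nabla\log u_1-\nabla\log u_2).\qedhere
\end{equation*}
\end{proof}

We apply this to convex combinations and to \emph{smoothed minima} $\Phi(s,t)=t\phi(s/t)$, where $\phi$ is a fine symmetric mollification of $\min(\cdot,1)$. A smoothed minimum satisfies $0\leq\Phi_a\leq1$ and $\Phi\leq\min(s,t)$, with equality unless $s/t$ is close to $1$.

Put $\sigma=\tau/2$ and $\beta_\pm=r^{-\gamma}\mp r^{-\gamma-\sigma}$.

\begin{lem}\label{lem-barrier}
There is $r_0$ such that on $\{r\geq r_0\}$ the functions $\beta_\pm$ are positive and decreasing in $r$, and
\begin{equation*}
-\nabla^2\beta_+\in\Gamma,\qquad[\nabla^2\beta_-,Q(\nabla r)]>0.
\end{equation*}
Moreover, for any constant $c\geq0$, $\cB[1+c\beta_+]\in\Gamma$ wherever $r\geq r_0$ and $c\beta_+\leq2$.
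\end{lem}
\begin{proof}
We compute
\begin{equation*}
-r^{n/2}\nabla^2\beta_\pm=aQ(\nabla r)\pm\sigma(\gamma+\sigma)r^{-\sigma}dr\otimes dr+O(r^{-\tau}),
\end{equation*}
with a scalar $a=\gamma+o(1)$. For $c>0$ the tensor $c^{-1}r^{n/2}\cB[1+c\beta_+]$ has the same form, with the upper sign and $a=\gamma/(1+c\beta_+)+o(1)$, uniformly when $c\beta_+\leq2$. The tensors $Q(\nabla r)$ and $dr\otimes dr$ are null, and their bracket is $(n-1)|\nabla r|^4$. Since $\sigma<\tau$, the assertions follow.
\end{proof}

Fix a smooth nonincreasing function $\zeta$ which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Let $\zeta_\rho=\zeta(r/\rho)$, extended by $1$ to $M_\rho$.

\begin{lem}\label{lem-mu}
If $A\in\Gamma$ outside a compact set, the limit $\mu=\mu(g)$ exists in $[0,\infty]$. If $\mu<\infty$ and $\psi=br^{-\gamma}+o(r^{-\gamma})$ is locally Lipschitz, then
\begin{equation}\label{flux}
\lim_{\rho\to\infty}\int_MT_A(\nabla\psi,\nabla\zeta_\rho)=(n-1)\omega\gamma b\mu.
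\end{equation}
\end{lem}
\begin{proof}
Near infinity $\dv(T_A\nabla\beta_+)=[A,\nabla^2\beta_+]\leq0$. So $-\int_{S_\rho}T_A(\nabla\beta_+,\nu)$ is nonnegative and nondecreasing for large $\rho$, and there is $\mu\in[0,\infty]$ with
\begin{equation}\label{sphere}
\rho^{1-n/2}\int_{S_\rho}T_A(\nu,\nu)\to(n-1)\omega\mu.
\end{equation}
Since $|A|\leq J$ near infinity, $\dv(T_A\nabla\frac{r^2}2)=(n-1+o(1))J$. Integration shows that $\mu$ is the limit \eqref{mu}.

For $\psi=r^{-\gamma}$, formula \eqref{flux} follows from \eqref{sphere}. For $\psi=o(r^{-\gamma})$ the integral equals $-\int\psi[A,\nabla^2\zeta_\rho]=o(\rho^{-\gamma-2})O(\rho^{n/2})=o(1)$.
\end{proof}

A locally Lipschitz function $\psi$ on the interior of $M$ is called \emph{admissible} if $[\nabla^2\psi,B]\leq0$ as a distribution for every smooth tensor $B$ with values in $\Gamma$. Such functions are superharmonic.

We will use the following standard fact. Suppose that $\psi_i$ are locally uniformly Lipschitz, that $\psi_i\to\psi$ locally uniformly, and that $\Delta\psi_i\leq C$. Then
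\begin{equation}\label{strong}
\nabla\psi_i\to\nabla\psi\quad\text{in }L^q_{loc}\text{ for all }q<\infty.
\end{equation}
Indeed, the measures $\Delta\psi_i$ are locally bounded, so $\int\chi\la\nabla\psi_i,\nabla(\psi_i-\psi)\ra\to0$ for every cutoff $\chi$. The metric may depend on $i$ here, provided it converges in $C^1$.

\begin{lem}\label{lem-asymp}
Let $\psi>0$ be admissible, with $\psi+r|\nabla\psi|=O(r^{-\gamma})$. Then there is $c>0$ such that $\rho^\gamma\psi(\rho x)\to c|x|^{-\gamma}$ as $\rho\to\infty$, locally uniformly and in $W^{1,2}_{loc}(\R^n\setminus\{0\})$. Moreover $\min_{S_\rho}\psi/\beta_-\leq c$ for $\rho\geq r_0$.
\end{lem}
\begin{proof}
By \eqref{TQ} the linear operator $L\phi=[\nabla^2\phi,Q(\nabla r)]$ is uniformly elliptic. We have $L\psi\leq0\leq L\beta_-$, and both functions vanish at infinity. By the maximum principle, $\min_{S_\rho}\psi/\beta_-$ is nondecreasing in $\rho$. Let $c$ be its limit.

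Any subsequential limit $\Psi$ of the rescaled functions satisfies $\Psi\geq c|x|^{-\gamma}$, with equality somewhere on the unit sphere. It is a weak supersolution of the Euclidean operator $L$, which annihilates $|x|^{-\gamma}$. The strong maximum principle \cite[Theorem 8.19]{GT} gives $\Psi=c|x|^{-\gamma}$. The gradients converge by \eqref{strong}.
\end{proof}

Our conformal deformations will preserve \eqref{cone} only up to small errors.

\begin{defn}
A \emph{factor of height} $\lambda\geq1$ is a smooth function $u:M\to[1,\lambda]$ such that $u=\lambda$ on $\Sigma$,
\begin{equation*}
\pt^j\big(u-1-c(u)r^{-\gamma}\big)=o(r^{-\gamma-j}),\qquad j=0,1,2,
\end{equation*}
for a constant $c(u)$, and $\cB[u]+\cE g\in\Gamma$ for some nonnegative $\cE\in C_c^\infty(M)$. We call $\cE$ a \emph{defect} of $u$. Its size $\|\cE\|$ is the sum of the $L^1$ and $L^\infty$ norms of $\cE+|\nabla\cE|$.
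\end{defn}

Let $U$ be a factor and $\tilde g=U^{4/\gamma}g$. Then $\tilde g$ is asymptotically flat of order $\tau$. The condition $H\leq0$ is preserved, because $\pt_\nu U\leq0$. The trace of \eqref{conf} gives
\begin{equation}\label{newmass}
\mu(\tilde g)=\mu(g)+2c(U).
\end{equation}
If $u$ is a factor for $\tilde g$, then $uU$ is a factor for $g$, since
\begin{equation}\label{product}
\cB_g[uU]=u\,\cB_g[U]+U\,\cB_{\tilde g}[u].
\end{equation}

The next lemma uses the relation between the $2$-Hessian operator and the $p$-Laplacian observed by Trudinger-Wang \cite{TW}.

\begin{lem}\label{lem-energy}
Let $u$ be a factor of height $\lambda$ with $\|\cE\|\leq1$. For $1<s\leq\lambda$,
\begin{equation*}
\int_{\{u\leq s\}}|\nabla u|^p\leq(s-1)\big(\omega(\gamma c(u))^{p-1}+C\|\cE\|\big),
\end{equation*}
where $C$ depends only on $n$ and on upper bounds for $\lambda$ and $c(u)$.
\end{lem}
\begin{proof}
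By \eqref{TQ} and $[Q,Q]=0$,
\begin{equation*}
-\dv(|\nabla u|^{p-2}\nabla u)=\tfrac2{n-2}|\nabla u|^{p-4}[\cB[u],Q(\nabla u)]\geq-C\cE|\nabla u|^{p-2}.
\end{equation*}
Multiply by $(s-u)_+$, which vanishes on $\Sigma$, and integrate. This gives
\begin{equation*}
\int_{\{u\leq s\}}|\nabla u|^p\leq(s-1)\big(\omega(\gamma c(u))^{p-1}+C\|\cE\|\,\|\nabla u\|_p^{p-2}\big).
\end{equation*}
The norm $\|\nabla u\|_p$ is finite, and the case $s=\lambda$ bounds it.
\end{proof}

\section{A mass-capacity inequality}

Everything rests on the following identity. It is a formula of Reilly's type \cite{Re}, in which the negative part of the Ricci term is cancelled by means of $\dv T_A=0$.

\begin{prop}\label{prop-id}
Let $u>0$ be smooth and let $\lambda$ be a constant. Write $\cB=\cB[u]$, $Q=Q(\nabla u)$ and
\begin{equation*}
X=uT_{\cB}\nabla u-\tfrac\gamma2(\lambda^2-u^2)T_A\nabla u.
\end{equation*}
Then
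\begin{equation}\label{key}
\dv X=-u[\cB,\cB]+\tfrac1\gamma[\cB,Q]+u[A,Q]+\tfrac\gamma2(\lambda^2-u^2)[A,-\nabla^2u].
\end{equation}
\end{prop}
\begin{proof}
Let $B=-\nabla^2u$. Then $\dv T_B=Ric(\nabla u)$, and by \eqref{TQ}
\begin{equation*}
uT_{\cB}\nabla u=uT_B\nabla u-\tfrac{n-1}\gamma|\nabla u|^2\nabla u.
\end{equation*}
We take the divergence and use \eqref{four}. The terms $T_B(\nabla u,\nabla u)$ cancel, and we obtain
\begin{equation*}
\dv(uT_{\cB}\nabla u)=uRic(\nabla u,\nabla u)-u[B,B]+\tfrac3\gamma[B,Q].
\end{equation*}
Here $[B,Q]=[\cB,Q]$ and $u[B,B]=u[\cB,\cB]+\frac2\gamma[\cB,Q]$. The second term of $X$ has divergence
\begin{equation*}
\gamma uT_A(\nabla u,\nabla u)+\tfrac\gamma2(\lambda^2-u^2)[A,B].
\end{equation*}
Add the two formulas and use \eqref{ric}.
\end{proof}

If $A\in\Gamma$ and $\cB[u]\in\pt\Gamma$, no term on the right of \eqref{key} is negative. So we solve a regularization of the degenerate equation $\cB[u]\in\pt\Gamma$. Li-Nguyen \cite{LN2} construct nonlinear Green's functions in a similar way.

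The next lemma is a variant of Guan's existence theorem \cite{Gu}. We include the proof because we need the precise form of the gradient estimate. The test functions follow \cite{CW,Ch,Gu,Tr}.

\begin{lem}\label{lem-dir}
There are $\lambda_0\in(1,2]$ and $C$, depending only on $n$, with the following property. Let $\bar u$ be smooth on $M_\rho$ and locally constant on $\pt M_\rho$, with $1<\bar u\leq\lambda_0$ and $\cB[\bar u]\in\Gamma$. For all small $\delta>0$ there is $u\in C^\infty(M_\rho)$ with $1\leq u\leq\bar u$, $u=\bar u$ on $\pt M_\rho$, and
\begin{equation}\label{approx}
\cB[u]+\gamma\delta g\in\Gamma,\qquad[\cB[u],\cB[u]]\leq C\delta^2.
\end{equation}
Let $0\leq\chi\leq1$ be a cutoff supported in the interior. If $|\nabla\chi|^2+|\nabla^2\chi|+|Rm|\leq K$ and $u-1\leq\theta$ on its support, then
\begin{equation}\label{grad}
\chi^2|\nabla u|^2\leq C(K\theta^2+\delta).
\end{equation}
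\end{lem}
\begin{proof}
Put $v=-\frac2\gamma\log u$ and
\begin{equation*}
Y=\nabla^2v+dv\otimes dv-\tfrac12|\nabla v|^2g+\delta g=\tfrac2{\gamma u}\cB[u]+\delta g.
\end{equation*}
Define $\underline v$ and $\underline Y$ from $\bar u$ in the same way. For $0\leq t\leq1$ consider the problem
\begin{equation*}
Y\in\Gamma,\qquad[Y,Y]=\phi:=(1-t)[\underline Y,\underline Y]+t\delta^2,\qquad v=\underline v\ \text{ on }\pt M_\rho.
\end{equation*}
A solution for $t=1$ with $\underline v\leq v\leq0$ satisfies \eqref{approx}.

Let $T=T_Y>0$ and $\cT=\tr T=(n-1)\tr Y\geq\delta$. The linearized operator is, up to a constant,
\begin{equation*}
\cL z=\la T,\nabla^2z\ra+2T(\nabla v,\nabla z)-\cT\la\nabla v,\nabla z\ra.
\end{equation*}
It has no term of order zero. So the set of solvable $t$ is open, and it contains an interval $[0,t_0]$ with $t_0>0$. The function $[Y,Y]^{1/2}$ is concave. By the Evans-Krylov and Schauder theories \cite[Chapter 17]{GT}, it suffices to bound $v$ in $C^2$ for $t\geq t_0$.

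\emph{Bounds for $v$.} We have $[Y,\underline Y]\geq\delta\cT$. Also $\phi\leq(1-\frac t2)[\underline Y,\underline Y]$, which implies $\phi\leq(1-\frac t4)[Y,\underline Y]$. For $z=\underline v-v$ we therefore find
\begin{equation}\label{sub}
\cL e^z=e^z\big([Y,\underline Y]-\phi+\tfrac12|\nabla z|^2\cT\big)\geq\tfrac t4\delta e^z\cT.
\end{equation}
Hence $v\geq\underline v$. Since $\Delta v\geq-n\delta$, we also have $v\leq\bar v$, where $\Delta\bar v=-n\delta$ and $\bar v=\underline v$ on the boundary. For small $\delta$ we have $\bar v\leq0$. These barriers also bound $\nabla v$ on the boundary.

\emph{The gradient.} First let $t=1$, so that $\phi$ is constant. We may assume $0<\theta\leq\lambda_0-1$. Put $\ep=2\theta/\gamma$, $y=\ep-v\in[\ep,2\ep]$ and $q=|\nabla v|^2$. Differentiating the equation gives $\cL q\geq-CKq\cT$. Also $\cL v\geq-(q+\delta)\cT$. At a positive maximum of $\chi^2qy^{-1/4}$ we have
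\begin{equation*}
\frac{\nabla q}q=-\frac{2\nabla\chi}\chi-\frac{\nabla v}{4y}.
\end{equation*}
For $e=\nabla v/|\nabla v|$ this gives
\begin{equation*}
Y(e,e)\leq-\frac q{8y}+\frac{\sqrt{Kq}}\chi+\frac q2+\delta.
\end{equation*}
Suppose that $\lambda_0-1$ is small and that $\chi^2q\geq C_1(K\ep^2+\delta)$ at this point, with $C_1$ large. Then $Y(e,e)\leq0$, so $T(e,e)\geq\cT/(n-1)$. On the other hand,
\begin{equation*}
0\geq\cL\log(\chi^2qy^{-1/4})\geq\frac{qT(e,e)}{8y^2}-C\cT\Big(\frac K{\chi^2}+\frac{q+\delta}\ep\Big).
\end{equation*}
This is impossible for suitable $\lambda_0(n)$ and $C_1(n)$, and \eqref{grad} follows.

For general $t$ take $\chi=1$. There is one more term, of size $|\nabla\phi|/\sqrt q$, and the same argument bounds $q$ at an interior maximum. Thus $\nabla v$ is bounded on $M_\rho$. In the rest of the proof the constants may depend on $g$, $\rho$, $\bar u$, $\delta$ and $t_0$.

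\emph{Second derivatives in the interior.} We have $[\nabla_lY,\nabla_lY]\leq[Y,\nabla_lY]^2/\phi\leq C$. So the Laplacian of the equation gives $\la T,\Delta Y\ra\geq-C$, and therefore
\begin{align*}
\cL\Delta v&\geq\cT|\nabla^2v|^2-2\la T,(\nabla^2v)^2\ra-C\cT(1+|\nabla^2v|),\\
\cL|\nabla v|^2&\geq2\la T,(\nabla^2v)^2\ra-C\cT.
\end{align*}
This bounds $\Delta v+|\nabla v|^2$ at an interior maximum. Since $|Y|\leq\tr Y$, it remains to bound $Y$ on the boundary.

\emph{Second derivatives on the boundary.} Extend the inner unit normal to a smooth field $\nu$ with $|\nu|\leq1$, and let $a=g-\nu\otimes\nu$. Take an orthonormal frame with $e_l\perp\nu$ for $l<n$. The matrix $TY$ is symmetric with trace $\phi$, and $(TY)_{il}^2\leq T_{ii}(YTY)_{ll}$. Hence
\begin{equation*}
|TY|\leq C\cT^{1/2}\la a,YTY\ra^{1/2}+C\cT.
\end{equation*}
The function $q_0=a(\nabla v,\nabla v)\geq0$ vanishes on the boundary, and
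\begin{equation*}
\cL q_0\geq\la a,YTY\ra-C|TY|-C\cT.
\end{equation*}
Let $\Psi=\la\xi,\nabla v\ra+b$, where the field $\xi$ and the function $b$ are bounded in $C^2$. Then $|\cL\Psi|\leq C|TY|+C\cT$, so $\cL(\Psi-q_0)\leq C\cT$. If $\Psi\geq0$ on the boundary, \eqref{sub} and the maximum principle give $\Psi\geq-C(1-e^z)$. Consequently
\begin{equation}\label{hopf}
\pt_\nu\Psi\geq-C\quad\text{at each boundary zero of }\Psi.
\end{equation}
Taking $b=0$ and $\pm\xi$ tangent to the boundary, we bound the mixed second derivatives. The tangential ones are bounded because $v$ is locally constant on the boundary.

On the boundary, with $\kappa=\dv_{\pt M_\rho}\nu$,
\begin{equation*}
0<T(\nu,\nu)=\kappa v_\nu-\tfrac{n-1}2v_\nu^2+(n-1)\delta=\tfrac{n-1}2(s_+-v_\nu)(v_\nu-s_-),
\end{equation*}
where $s_-<0<s_+$ are fixed smooth functions. Since $v_\nu\geq\underline v_\nu>s_-$, the quantity $T(\nu,\nu)$ is comparable to $s_+-v_\nu$. Let $d$ be the minimum of $s_+-v_\nu$, attained at $x_0$. Applying \eqref{hopf} to $\Psi=s_+-v_\nu-d$ gives $Y(\nu,\nu)\leq C$ at $x_0$. Since
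\begin{equation*}
\phi\leq2Y(\nu,\nu)T(\nu,\nu)+T(\nu,\nu)^2,
\end{equation*}
we get $d\geq1/C$. So $T(\nu,\nu)\geq1/C$ on the whole boundary. Finally the equation gives $Y(\nu,\nu)T(\nu,\nu)\leq C$ there, which bounds $Y(\nu,\nu)$.
\end{proof}

We now construct the potential of $\Sigma$. When $\cE=0$, statement (a) below reads $\mu+2c\leq\lambda^2\mu$. This is the mass-capacity inequality. Statement (b) says that $u$ is constant inside every enclosure of least area.

\begin{prop}\label{prop-pot}
Suppose that $H\leq0$, that $A+\cE g\in\Gamma$ for some nonnegative $\cE\in C_c^\infty(M)$, and that $\mu=\mu(g)<\infty$. Let $1<\lambda\leq\lambda_0$. Then there is a continuous admissible function $u:M\to(1,\lambda]$, with $c=\lim r^\gamma(u-1)>0$, such that:
\begin{itemize}
\item[(a)] $2c^2\leq(\lambda^2-1)\mu c+C(n)\|\cE\|(1+c^2)$.
\item[(b)] $\int_Mf|\nabla u|\leq2e_g(f)$ for all $f\in\cF$.
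\item[(c)] There are factors $\hat u_i$ of height $\lambda$, with defects tending to zero, such that $c(\hat u_i)\to c$ and $\nabla\hat u_i\to\nabla u$ in $L^2(M_\rho)$ for every $\rho$.
\item[(d)] If $\cE=0$, the nonnegative measure $\vartheta=-\dv(T_A\nabla u)$ on the interior of $M$ satisfies
\begin{equation*}
\int[A,Q(\nabla u)]+\gamma\int(\lambda-u)\,d\vartheta\leq C(n)\,c\,\big((\lambda^2-1)\mu-2c\big).
\end{equation*}
\end{itemize}
\end{prop}
\begin{proof}
Let $c_0=2(\lambda-1)/\beta_+(r_0)$. Let $\bar u$ equal $\lambda$ on $M_{r_0}$, and a smoothed minimum of $\lambda$ and $1+c_0\beta_+$ outside. By Lemmas \ref{lem-glue} and \ref{lem-barrier}, $\cB[\bar u]\in\Gamma$. Lemma \ref{lem-dir} gives functions $u_i$ on an exhausting sequence of domains, with $\delta_i\to0$. They satisfy $-\nabla^2u_i+\gamma\delta_ig\in\Gamma$, and in particular $\Delta u_i\leq C\delta_i$.

By \eqref{grad}, a subsequence converges locally uniformly in the interior to an admissible function $u$. Let $h_0$ be the harmonic function on $M_{r_0}$ which is $1$ on $\Sigma$ and $0$ on $S_{r_0}$. From the maximum principle, the bound $u\leq\bar u$, and \eqref{grad} on dyadic annuli, we see that $\psi=(u-1)/(\lambda-1)$ satisfies
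\begin{equation}\label{bounds}
\psi\geq h_0\ \text{ on }M_{r_0},\qquad\psi+r|\nabla\psi|\leq Cr^{-\gamma}\ \text{ for }r\geq r_0.
\end{equation}
This constant $C$ and the interior Lipschitz bounds for $\psi$ do not depend on $\lambda$. It follows that $u$ is continuous up to $\Sigma$. Since $u$ is superharmonic, $u>1$. Lemma \ref{lem-asymp}, applied to $u-1$, gives $c$.

\emph{Proof of (c).} Given $c'>c$, take $\rho$ so large that $u<1+c'\beta_+\leq3$ on $S_\rho$. Take $\eta>0$ so small that $(1-\eta)u+\eta\lambda<1+c'\beta_+$ on $S_\rho$. Then take $\rho'>\rho$ with $c'\beta_+(\rho')<\eta(\lambda-1)$. For large $i$ define $\hat u$ to be $(1-\eta)u_i+\eta\lambda$ on $M_\rho$, to be $1+c'\beta_+$ outside $M_{\rho'}$, and to be a smoothed minimum of the two in between.

By Lemma \ref{lem-glue}, $\hat u$ is a factor of height $\lambda$ with defect $\gamma\delta_i\zeta_{\rho'}$. We let $c'\to c$, $\rho\to\infty$ and $\eta\to0$, take $i$ large enough at each stage, and keep only these indices. Lemma \ref{lem-energy} then gives
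\begin{equation}\label{Lp}
\|\nabla u\|_p^p\leq\limsup\|\nabla\hat u_i\|_p^p\leq(\lambda-1)\omega(\gamma c)^{p-1}.
\end{equation}
By \eqref{strong} and \eqref{Lp}, both $\nabla\hat u_i$ and $\nabla u_i$ converge to $\nabla u$ in $L^2$ on each $M_\rho$.

\emph{Proof of (a) and (d).} Let $X_i$ be the field of Proposition \ref{prop-id} for $u_i$. On $\Sigma$ we have $u_i=\lambda$ and $\nabla u_i=-|\nabla u_i|\nu$, so
\begin{equation*}
\la X_i,\nu\ra=-\lambda H|\nabla u_i|^2+\tfrac{n-1}\gamma|\nabla u_i|^3\geq0.
\end{equation*}
Hence $\int\zeta_\rho\dv X_i\leq-\int\la X_i,\nabla\zeta_\rho\ra$. On the right we integrate by parts, using the identity
\begin{equation*}
uT_{\nabla^2u}\nabla u=\dv\big(u\,(du\otimes du-|\nabla u|^2g)\big).
\end{equation*}
By \eqref{strong}, the right side then converges as $i\to\infty$ to
\begin{equation*}
\int u[du\otimes du,\nabla^2\zeta_\rho]+\tfrac{n-1}\gamma\int|\nabla u|^2\la\nabla u,\nabla\zeta_\rho\ra+\tfrac\gamma2\int(\lambda^2-u^2)T_A(\nabla u,\nabla\zeta_\rho).
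\end{equation*}
Now let $\rho\to\infty$. By Lemma \ref{lem-asymp} the first term tends to $-(n-1)\omega\gamma^2c^2$. The second is $O(\rho^{-\gamma})$. For the third we apply \eqref{flux} to the function $\frac\gamma2\int_1^u(\lambda^2-s^2)ds$. We conclude that
\begin{equation}\label{upper}
\limsup_{\rho\to\infty}\limsup_{i\to\infty}\int\zeta_\rho\dv X_i\leq\tfrac12(n-1)\omega\gamma^2\,c\,\big((\lambda^2-1)\mu-2c\big).
\end{equation}

Put $A'=A+\cE g\in\Gamma$. By \eqref{key} and \eqref{approx}, on $M_{2\rho}$ we have
\begin{align*}
\dv X_i\geq{}&u_i[A',Q(\nabla u_i)]+\tfrac\gamma2(\lambda^2-u_i^2)[A',-\nabla^2u_i+\gamma\delta_ig]\\
&-C\cE|\nabla u_i|^2+\tfrac{\gamma(n-1)}2(\lambda^2-u_i^2)\cE\Delta u_i-C_\rho\delta_i(1+|\nabla u_i|^2).
\end{align*}
The two terms in the first line are nonnegative. We integrate the term with $\Delta u_i$ by parts; there is no boundary term because $u_i=\lambda$ on $\Sigma$. So the left side of \eqref{upper} is at least $-C\|\cE\|(1+\|\nabla u\|_p^2)$, and (a) follows from \eqref{Lp}. If $\cE=0$, we keep the two nonnegative terms and obtain (d) by lower semicontinuity.

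\emph{Proof of (b).} We use the level sets of $u_i$ as a calibration, as in \cite{HI}. For $\ep>0$ let $q=(\ep^2+|\nabla u_i|^2)^{1/2}$ and $\xi=-\nabla u_i/q$. For $B\in\Gamma$ we have
\begin{equation*}
\la g-\xi\otimes\xi,B\ra=(1-|\xi|^2)\tr B+T_B(\xi,\xi)\geq0.
\end{equation*}
Also $\la g-\xi\otimes\xi,Q(\nabla u_i)\ra\geq\frac n2|\nabla u_i|^2$. Since $u_i\leq2$, \eqref{approx} gives
\begin{equation*}
\dv\xi=\frac1q\la g-\xi\otimes\xi,-\nabla^2u_i\ra\geq\frac12|\nabla u_i|-\ep-\frac{C\delta_i}\ep.
\end{equation*}
For $s>0$ let $\phi=(1-(\lambda-u_i)/s)_+$. Then $f\phi\in\cF$, and $f(1-\phi)=0$ on $\Sigma$. Therefore
\begin{align*}
\int f(1-\phi)\dv\xi&\leq\int(1-\phi)|\nabla f|-\int f|\nabla\phi|+\frac\ep s\int f\\
&\leq\int|\nabla f|-\int|\nabla(f\phi)|+\frac\ep s\int f\leq e_g(f)+\frac\ep s\int f.
\end{align*}
Let $i\to\infty$, then $\ep\to0$, and then $s\to0$. Since $\nabla u=0$ almost everywhere on $\{u=\lambda\}$, we obtain (b).
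\end{proof}

\section{The proof of Theorem \ref{thm3}}

Let $g$ be as in Theorem \ref{thm3}. The limit $\mu(g)$ exists by Lemma \ref{lem-mu}, and we may assume that it is finite.

To handle the defects we work with sequences. A sequence $U^i$ of factors for $g$ is \emph{good} if the $U^i$ have a common height, their defects tend to zero, and the metrics $g^i=(U^i)^{4/\gamma}g$ have finite limits $\lim\mu(g^i)$ and $\lim\cA(g^i)$. We call these limits the mass and the area of the sequence. Functions $f^i\in\cF$ are \emph{minimizing} for it if $e_{g^i}(f^i)\to0$. We pass to subsequences without comment. The $L^{p'}$ norms below refer to $g$.

\begin{lem}\label{lem-step}
Let $U_0^i$ be good, with mass $\mu_0$, area $\cA_0$ and minimizing functions $f_0^i$. Let $1<\lambda\leq\lambda_0$. Then there is a good sequence $U_1^i$, with mass $\mu_1$, area $\cA_1$ and minimizing functions $f_1^i\geq f_0^i$, such that $U_0^i\leq U_1^i\leq\lambda U_0^i$ and
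\begin{equation}\label{step}
\mu_1\leq\lambda^2\mu_0,\qquad\cA_1\geq\lambda^k\cA_0-C(\lambda-1)\liminf_{i\to\infty}\|f_1^i-f_0^i\|_{p'}.
\end{equation}
Here $C$ depends only on $n$ and on upper bounds for $\mu_0$ and the height of $U_0^i$.
\end{lem}
\begin{proof}
The metrics $g^i=(U_0^i)^{4/\gamma}g$ are uniformly equivalent to $g$. By \eqref{conf} they satisfy the hypotheses of Proposition \ref{prop-pot}, with $\|\cE\|\to0$. We drop the index $i$ from functions, compute in $g^i$, and write $o(1)$ for terms which vanish as $i\to\infty$.

By Proposition \ref{prop-pot} and Lemma \ref{lem-energy}, there are factors $u$ for $g^i$, of height $\lambda$ and with defects tending to zero, such that
\begin{gather*}
2c(u)\leq(\lambda^2-1)\mu_0+o(1),\qquad\int f_0|\nabla u|=o(1),\\
\|\nabla u\|_p\leq C(\lambda-1)+o(1).
\end{gather*}
Put $U_1=uU_0$. By \eqref{newmass} and \eqref{product} this sequence is good, and $\mu_1\leq\lambda^2\mu_0$.

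For $f\in\cF$, the total variation of $f$ in the new metric is $\int u^k|\nabla f|$. Since $(u/\lambda)^kf\in\cF$, the product rule gives
\begin{equation}\label{prodrule}
\int u^k|\nabla f|\geq\lambda^k\cA(g^i)-C\int f|\nabla u|.
\end{equation}
Let $f'$ be minimizing for $U_1$, and put $f_1=\max(f_0,f')$. We apply \eqref{prodrule} to $\min(f_0,f')$ and obtain
\begin{align*}
\int u^k|\nabla f_1|&=\int u^k\big(|\nabla f'|+|\nabla f_0|-|\nabla\min(f_0,f')|\big)\\
&\leq\cA_1+\lambda^k\cA_0-\lambda^k\cA_0+o(1).
\end{align*}
So $f_1$ is minimizing. Now apply \eqref{prodrule} to $f_1$, and note that
\begin{equation*}
\int f_1|\nabla u|\leq C\|f_1-f_0\|_{p'}\|\nabla u\|_p+o(1).
\end{equation*}
The norms $\|f_1-f_0\|_{p'}$ are bounded by \eqref{sob}, and \eqref{step} follows.
\end{proof}

Theorem \ref{thm3} is the case $U_0^i\equiv1$ of the next proposition. The general case is needed for Theorem \ref{thm2}.

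\begin{prop}\label{prop-main}
A good sequence $U_0^i$ of height at most $2$, with mass $\mu_0$ and area $\cA_0$, satisfies $2\mu_0\geq(\cA_0/\omega)^{\gamma/(n-1)}$.
\end{prop}
\begin{proof}
Fix $\ep\in(0,1)$. Choose $r_1$ such that on $\{r\geq r_1\}$ the areas and the integrals $\int|\nabla f|^p$ computed with $g$ and with $g_E$ differ at most by a factor $1+\ep$. Let $\Lambda$ be large, and let $\lambda=\Lambda^{1/N}$ for a large integer $N$.

We apply Lemma \ref{lem-step} $N$ times. This gives good sequences $U_j$, $0\leq j\leq N$, with masses $\mu_j\leq\lambda^{2j}\mu_0$, areas $\cA_j\leq\lambda^{jk}\cA_0$, and minimizing functions $f_0\leq\dots\leq f_N$. We again omit $i$. Since $(f_{j+1}-f_j)^{p'}\leq f_{j+1}^{p'}-f_j^{p'}$, H\"older's inequality and \eqref{sob} give, for large $i$,
\begin{equation*}
\sum_{j<N}\|f_{j+1}-f_j\|_{p'}\leq N^{1/p}\|f_N\|_{p'}\leq C_\Lambda N^{1/p}.
\end{equation*}
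As $\lambda-1\leq C_\Lambda/N$, summing \eqref{step} yields $\Lambda^{-k}\cA_N\geq\cA_0-C_\Lambda N^{1/p-1}$.

Fix $N$ so large that this error is less than $\ep\cA_0$ and $\lambda^2\leq1+\ep$. Then fix a large $i$, and put $V=U_N/\Lambda$. Every coordinate sphere encloses $\Sigma$. So, with the Euclidean area element,
\begin{equation}\label{lower}
\int_{S_r}V^k\,dS\geq\bar\cA:=\frac{1-\ep}{1+\ep}\cA_0,\qquad r\geq r_1.
\end{equation}

Next we bound the superlevel sets of $V$. Let $\frac\omega n\rho_j^n$ be the Euclidean volume of $\{r>r_1,\ U_j>2\}$. Suppose that this set is not empty. The function
\begin{equation*}
F=\max\big(\min(U_j,2)-1,\ \zeta_{r_1}\big),
\end{equation*}
extended by $1$ to the ball $\{r\leq r_1\}$ of $\R^n$, equals $1$ on the set and tends to zero at infinity. The Euclidean isocapacitary inequality \cite{Ma} states that balls minimize the $p$-capacity among sets of given volume. Together with Lemma \ref{lem-energy} for $s=2$, it gives
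\begin{equation*}
\omega(\gamma\rho_j^\gamma)^{p-1}\leq\int_{\R^n}|DF|^p\,dx\leq(1+\ep)\omega(\gamma c(U_j))^{p-1}+C.
\end{equation*}
By \eqref{newmass}, $2c(U_j)\leq\lambda^{2j}\mu_0+1$. Hence
\begin{equation*}
\rho_j^\gamma\leq\tfrac12(1+\ep)\lambda^{2j}\mu_0+C.
\end{equation*}
Here and below $C$ is independent of $\Lambda$ and $N$, because $i$ was chosen after them.

We have $V\leq\lambda^{-j}U_j$ for each $j$, and in particular $V\leq2$. Given $t\in[2/\Lambda,2]$, choose $j$ with $2\lambda^{-j}\leq t<2\lambda^{1-j}$. Then $\{V>t\}\subset\{U_j>2\}$. With $\bar\mu=(1+\ep)^2\mu_0$ we obtain
\begin{equation*}
\big|\{r>r_1,\ V>t\}\big|\leq\frac\omega n\big(2\bar\mu t^{-2}+C\big)^{n/\gamma}.
\end{equation*}
Put $\rho=\Lambda^{2/\gamma}$. The part of $\{r_1<r<\rho\}$ where $V\leq2/\Lambda$ contributes a bounded amount to $\int V^{2n/\gamma}dx$. Therefore
\begin{align*}
\int_{r_1<r<\rho}V^{2n/\gamma}dx&\leq C+\frac{2\omega}\gamma\int_{2/\Lambda}^2(2\bar\mu+Ct^2)^{n/\gamma}\frac{dt}t\\
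&\leq\omega(2\bar\mu)^{n/\gamma}\log\rho+C.
\end{align*}
On the other hand $2n/\gamma=kn/(n-1)$. So \eqref{lower} and H\"older's inequality on each sphere give
\begin{equation*}
\int_{r_1<r<\rho}V^{2n/\gamma}dx\geq\omega(\bar\cA/\omega)^{\frac n{n-1}}\log\frac\rho{r_1}.
\end{equation*}
Divide by $\log\rho$, let $\Lambda\to\infty$, and then let $\ep\to0$.
\end{proof}

\section{The proofs of Theorem \ref{thm1} and Theorem \ref{thm2}}

By Theorem \ref{thm3} we know that $\mu>0$. So Theorem \ref{thm1} follows from Theorem \ref{thm3} and the next proposition.

\begin{prop}\label{prop-m2}
Assume \eqref{cone}, $\tau>\frac{n-4}3$, $L_2\in L^1(M)$ and $\mu>0$. Then $\mu<\infty$ and $m_2\geq\mu^2$.
\end{prop}
\begin{proof}
\emph{Linearization.} Extend $h=g-g_E$ from a neighborhood of infinity to a smooth tensor on $\R^n$. All operations in this proof are Euclidean. Let $Rm^0$, $P^0$, $A^0$, $J^0$ and $W^0$ be the linearized curvatures of $h$. They are $O(r^{-\tau-2})$, and they differ from those of $g$ by $O(r^{-2\tau-2})$.

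Since $3\tau>n-4$ and $|W|^2\leq L_2$, we have $L_2(Rm^0)\in L^1$ and $W^0\in L^2$. Moreover $A^0-E\in\Gamma$ for a tensor $E=O(r^{-2\tau-2})$, and $E\in L^2$. The tensor $P^0$ is divergence free, so $\pt_i((P^0)^{ijkl}\pt_lh_{jk})=\frac12L_2(Rm^0)$. Replacing $P$ by $P^0$ does not change the limit which defines $m_2$. By \eqref{L2},
\begin{equation}\label{lin}
(n-1)\omega m_2=\int_{\R^n}\Big([A^0,A^0]+\frac{|W^0|^2}{4(n-2)(n-3)}\Big).
\end{equation}

Let $v$ be the Newtonian potential of $J^0$, so that $-\Delta v=J^0$. Then $|v|+r|Dv|=O(r^{-\tau})$, and the quadratic means of $D^2v$ on dyadic annuli are $O(r^{-\tau-2})$. The tensor $Z=A^0+D^2v$ is trace free and divergence free. Hence
\begin{equation*}
\Delta Z_{jk}=\pt_i(\pt_iA^0_{jk}-\pt_jA^0_{ik}).
\end{equation*}
By the Bianchi identity, the right side is a constant multiple of $\pt_i\pt_lW^0_{ijkl}$. This equation has a solution in $L^2$, given by Riesz transforms of $W^0$. It differs from $Z$ by a harmonic tensor whose quadratic means on large balls tend to zero. So $Z\in L^2$.

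The linearized curvature $Rm^1$ of $h-2vg_E$ has Weyl part $W^0$ and Schouten part $Z$, so it lies in $L^2$. Let $P^1$ be the corresponding tensor $P$. By the Bianchi identity, the Fourier transform $\widehat{Rm^1}(\xi)$ vanishes when its first two arguments are orthogonal to $\xi$. Also $\widehat{P^1}(\xi)$ vanishes when one of its arguments is $\xi$. Plancherel's theorem gives $\int L_2(Rm^1)=0$, that is, $\int|W^0|^2=4(n-2)(n-3)\int|Z|^2$. So \eqref{lin} becomes
\begin{equation}\label{m2div}
(n-1)\omega m_2=\int_{\R^n}\big([A^0,A^0]+|Z|^2\big)=\int_{\R^n}\dv(T_{D^2v}Dv+2Z\,Dv),
\end{equation}
and the integrand is in $L^1$.

\emph{The size of $v$.} Since $2\tau>\gamma$, we have $r^{-n/2}\int_{B_r}J^0\to\omega\mu$. Hence the spherical means $\bar v$ of $v$ satisfy
\begin{equation}\label{mean}
r^\gamma\bar v(r)\to\mu/\gamma\in(0,\infty].
\end{equation}
The negative part of $J^0$ is $O(r^{-2\tau-2})$, and its potential is $O(r^{-2\tau})$. For large $r$, the potential of the positive part is at least $C^{-1}r^{2-n}\int_{B_r}J^0\geq C^{-1}r^{-\gamma}$. So $v>0$ outside some open ball $B$.

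For small $s>0$ put $\Omega_s=B\cup\{v>s\}$ and $G_s=\R^n\setminus\Omega_s$. The sets $\Omega_s$ are bounded, they exhaust $\R^n$ as $s\to0$, and $v=s$ on $\pt\Omega_s$.

\emph{A flux estimate.} For regular values $s\to0$, \eqref{m2div} gives
\begin{equation}\label{level}
\int_{\pt\Omega_s}T_{-D^2v}(\nu,\nu)|Dv|\leq(n-1)\omega m_2+o(1)+2\int_{\pt\Omega_s}|Z||Dv|.
\end{equation}
Let $z(s)=\int_{\pt\Omega_s}|Dv|^3$ and $I(s)=\int_0^sz=\int_{G_s}|Dv|^4<\infty$. Since $3\tau>n-4$, the field $|Dv|^2Dv$ has no flux at infinity. So $z(s)=\int_{G_s}\dv(|Dv|^2Dv)$.

We have $[D^2v,Q(Dv)]\leq C(|Z|+|E|)|Dv|^2$. Therefore \eqref{four}, \eqref{level} and the coarea formula yield
\begin{align*}
z(s)&\leq(\gamma\omega m_2+o(1))s+C\int_{G_s}(|Z|+|E|)|Dv|^2\\
&\leq(\gamma\omega m_2+o(1))s+o(1)I(s)^{1/2}.
\end{align*}
Integrating in $s$ shows that $I(s)=O(s^2)$. Thus $m_2\geq0$, and for any $\bar m>\sqrt{m_2}$ we have $z(s)\leq\gamma\omega\bar m^2s$ for almost all small $s$.

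\emph{Symmetrization.} We finish by Talenti's method \cite{Ta}. Write $|\Omega_s|=\frac\omega n\rho(s)^n$. The isoperimetric and H\"older inequalities give, for almost all small $s$,
\begin{equation*}
\omega\rho^{n-1}\leq|\pt\Omega_s|\leq z^{1/4}(-\omega\rho^{n-1}\rho')^{3/4}.
\end{equation*}
So $-\rho^{-(n-1)/3}\rho'\geq(\gamma\bar m^2s)^{-1/3}$. Integration from $0$ gives $\rho(s)^\gamma\leq\bar m/(\gamma s)$. Thus, for small $s$, the set $\{v>s\}$ has no more volume than $\{\frac{\bar m}\gamma|x|^{-\gamma}>s\}$. It follows that
\begin{equation*}
\int_{B_r}v\leq C+\frac{\bar m}\gamma\int_{B_r}|x|^{-\gamma}
\end{equation*}
for all $r$. By \eqref{mean}, $\mu\leq\bar m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
The metric \eqref{schw} has $A=mw^{-n/2}Q(\nu)\in\Gamma$, where $\nu$ is the radial unit vector, and it gives equality. Conversely, assume equality in \eqref{penrose}. By Theorem \ref{thm3} and Proposition \ref{prop-m2},
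\begin{equation}\label{equal}
2\mu=(\cA/\omega)^{\gamma/(n-1)},\qquad\cA=\cA(g)=|\Sigma|.
\end{equation}
Let $u_\lambda$ and $c_\lambda$ be given by Proposition \ref{prop-pot} for $g$, with $\cE=0$.

\emph{Step 1. We show that $(\lambda^2-1)\mu-2c_\lambda=o(\lambda-1)$ as $\lambda\to1$.} Let
\begin{equation*}
\Theta(\eta)=\sup\Big\{\int f^{p'}:\ f\in\cF,\ e_g(f)\leq\eta\Big\}.
\end{equation*}
This function is nondecreasing, and it is finite by \eqref{sob}. Choose $f_0^i$ with $e_g(f_0^i)\to0$ and $\int(f_0^i)^{p'}\to\Theta(0+)$.

Apply Lemma \ref{lem-step} to $U_0^i\equiv1$, using factors which approximate $u_\lambda$. Then $\mu_1=\mu+2c_\lambda$. Since $1\leq U_1^i\leq\lambda$, we have $\limsup e_g(f_1^i)\leq(\lambda^k-1)\cA$. Therefore
\begin{equation*}
\limsup_{i\to\infty}\|f_1^i-f_0^i\|_{p'}^{p'}\leq\Theta\big(2(\lambda^k-1)\cA\big)-\Theta(0+),
\end{equation*}
which tends to zero as $\lambda\to1$. By \eqref{step}, $\cA_1\geq\lambda^k\cA-o(\lambda-1)$. Proposition \ref{prop-main} and \eqref{equal} now give $\mu+2c_\lambda\geq\lambda^2\mu-o(\lambda-1)$. The inequality $\mu+2c_\lambda\leq\lambda^2\mu$ is Proposition \ref{prop-pot}(a).

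\emph{Step 2. The limiting potential.} We use \eqref{bounds}, the interior Lipschitz bounds and \eqref{strong}. Along a sequence $\lambda\to1$, the functions $(u_\lambda-1)/(\lambda-1)$ converge in the interior, locally uniformly and in $W^{1,2}_{loc}$, to an admissible function $\psi$. This function satisfies \eqref{bounds}, it is continuous, $0<\psi\leq1$, and $\psi=1$ on $\Sigma$.

We have $c_\lambda/(\lambda-1)\to\mu$. So the last assertion of Lemma \ref{lem-asymp}, applied to $u_\lambda-1$, gives $\min_{S_\rho}\psi/\beta_-\leq\mu$. Applying the lemma to $\psi$ itself, we find
\begin{equation}\label{cpsi}
\psi=c_\psi r^{-\gamma}+o(r^{-\gamma}),\qquad0<c_\psi\leq\mu.
\end{equation}
Let $O=\{\psi<1\}$. By the minimum principle $O$ has no bounded component, so it is connected. Divide the inequality of Proposition \ref{prop-pot}(d) by $(\lambda-1)^2$ and use Step 1. We get
\begin{equation}\label{limit}
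[A,Q(\nabla\psi)]=0\ \text{ a.e.},\qquad\dv(T_A\nabla\psi)=0\ \text{ in }O.
\end{equation}

In particular $\psi$ is smooth on the open subset of $O$ where $T_A>0$. Let $O'$ be the part of this subset where $\nabla\psi\neq0$. By \eqref{flux} and \eqref{cpsi}, $T_A\nabla\psi\neq0$ on a subset of $O$ of positive measure. At almost every point of that subset $A$ is a positive multiple of $Q(\nabla\psi)$, so $T_A>0$ by \eqref{TQ}. Hence $O'$ is not empty.

\emph{Step 3. The metric on $O$.} On $O'$ let $\nu=-\nabla\psi/|\nabla\psi|$. Both $A$ and $-\nabla^2\psi$ lie in $\Gamma$, so \eqref{limit} implies
\begin{equation*}
A=aQ(\nu),\qquad-\nabla^2\psi=bQ(\nu),\qquad a>0,\quad b\geq0.
\end{equation*}
The second equation gives $\nabla|\nabla\psi|=-(\gamma+1)b\nu$. So $|\nabla\psi|$ and $b$ are locally constant on the level sets. The level sets are umbilic, with principal curvatures $b/|\nabla\psi|$. Thus locally
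\begin{equation*}
g=dt^2+w(t)^2g_F,\qquad\nu=\pt_t,\qquad w'/w=b/|\nabla\psi|.
\end{equation*}
For such a metric, the equation $A=aQ(\nu)$ means that
\begin{equation*}
w''=\gamma aw,\qquad Ric_F=(n-2)(w'^2+2aw^2)g_F.
\end{equation*}
We scale $g_F$ so that $w'^2+2aw^2=1$. This defines $w$ globally on $O'$, and $|\nabla w|\leq1$. By differentiation, the three functions
\begin{equation*}
m=aw^{n/2},\qquad\ell=|\nabla\psi|w^{\gamma+1},\qquad\psi+\frac\ell{\gamma m}w'
\end{equation*}
are locally constant. Moreover $w'=(1-2mw^{-\gamma})^{1/2}$.

Consider a smooth path in $O$ which starts in $O'$. As long as it stays in $O'$, the function $w$ is bounded along it, so $a$ and $|\nabla\psi|$ are bounded away from zero. At a first exit point we would have $T_A>0$ by continuity. Then $\psi$ would be smooth near that point, with $\nabla\psi\neq0$. So there is no exit point, and $O'=O$.

At infinity $a\to0$, so $w\to\infty$, and hence $\psi=\frac\ell{\gamma m}(1-w')$. The map $\psi:O\to(0,1)$ is proper and has no critical point. Therefore $O=(t_0,\infty)\times F$ with $F$ closed, and $w/r\to1$ at infinity. The curvature of $g$ is $o(r^{-2})$, so $g_F$ has constant curvature one. The end is simply connected, so $F$ is the unit sphere.

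Now $J=\frac n2mw^{-n/2}$ gives $m=\mu$, and \eqref{cpsi} gives $\ell/\gamma=c_\psi\leq m$. Since $\psi\to1$ as $t\to t_0$, we must have $\ell=\gamma m$, and $w'\to0$ as $t\to t_0$. So $O$ is isometric to the whole interior of \eqref{schw}, with $m=\mu$.

\emph{Step 4. The horizon.} Following the normal geodesics, we extend this isometry to a local isometry of the closed manifold \eqref{schw} into $M$. It maps the horizon onto $\pt O$ by a totally geodesic immersion. By \eqref{equal}, the area of this immersion is $|\Sigma|$.

Suppose that $\pt O$ does not meet $\Sigma$. Two sheets of the immersion can meet only tangentially, with $O$ on opposite sides, and then they coincide locally because they are totally geodesic. In that case every point would be a double point. Then $\overline O$ would be open and closed in $M$, which is impossible. So $\pt O$ is embedded. It encloses $\Sigma$ and has the same area, contrary to the hypothesis.

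Hence $\pt O$ touches $\Sigma$. By the maximum principle for minimal hypersurfaces, it is a component of $\Sigma$. Then $\overline O$ is open and closed, so $M=\overline O$. The extended map is injective on the horizon, because $M$ lies on one side of $\Sigma$. Thus it is an isometry.
\end{proof}

\begin{rem}
Theorem \ref{thm1} covers many metrics which are not locally conformally flat. Let $U=1+|x-x_1|^{-\gamma}+|x-x_2|^{-\gamma}$, and remove from $\R^n$ two small balls about $x_1$ and $x_2$. The metric $U^{4/\gamma}g_E$ has $H<0$. By the formula in the proof of Lemma \ref{lem-glue}, its Schouten tensor lies in $\Gamma$, and in the interior of $\Gamma$ away from the line through $x_1$ and $x_2$. So the hypotheses survive every $C^2$-small perturbation supported in a given compact set which avoids this line.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ADM} R. Arnowitt, S. Deser and C. W. Misner, {\it Coordinate invariance and energy expressions in general relativity}, Phys. Rev. (2) \textbf{122} (1961), 997-1006.

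\bibitem{Ba} R. Bartnik, {\it The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. \textbf{39} (1986), 661-693.

\bibitem{BZ} Y. Bi and J. Zhu, {\it Riemannian Penrose inequality in all dimensions}, arXiv:2605.00680.

\bibitem{Br} H. L. Bray, {\it Proof of the Riemannian Penrose inequality using the positive mass theorem}, J. Differential Geom. \textbf{59} (2001), 177-267.

\bibitem{BL} H. L. Bray and D. A. Lee, {\it On the Riemannian Penrose inequality in dimensions less than eight}, Duke Math. J. \textbf{148} (2009), 81-106.

\bibitem{BW} S. Brendle and Y. Wang, {\it A dimension descent scheme for the positive mass theorem in arbitrary dimension}, preprint, 2026.

\bibitem{Ch} S.-Y. S. Chen, {\it Local estimates for some fully nonlinear elliptic equations}, Int. Math. Res. Not. (2005), 3403-3425.

\bibitem{CW} K.-S. Chou and X.-J. Wang, {\it A variational theory of the Hessian equation}, Comm. Pure Appl. Math. \textbf{54} (2001), 1029-1064.

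\bibitem{dSG} A. de Sousa and F. Gir\~ao, {\it The Gauss-Bonnet-Chern mass of higher codimension graphical manifolds}, arXiv:1509.00456.

\bibitem{FW} H. Fang and W. Wei, {\it A $\sigma_2$ Penrose inequality for conformal asymptotically hyperbolic 4-discs}, arXiv:2003.02875.

\bibitem{GWW} Y. Ge, G. Wang and J. Wu, {\it A new mass for asymptotically flat manifolds}, Adv. Math. \textbf{266} (2014), 84-119.

\bibitem{GWW2} Y. Ge, G. Wang and J. Wu, {\it The Gauss-Bonnet-Chern mass of conformally flat manifolds}, Int. Math. Res. Not. (2014); arXiv:1212.3213.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, {\it Elliptic partial differential equations of second order}, Classics in Mathematics, Springer, 2001.

\bibitem{Gu} B. Guan, {\it Conformal metrics with prescribed curvature functions on manifolds with boundary}, Amer. J. Math. \textbf{129} (2007), 915-942.

\bibitem{HI} G. Huisken and T. Ilmanen, {\it The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. \textbf{59} (2001), 353-437.

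\bibitem{Lam} M.-K. G. Lam, {\it The graphs cases of the Riemannian positive mass and Penrose inequalities in all dimensions}, arXiv:1010.4256.

\bibitem{LWX} H. Li, Y. Wei and C. Xiong, {\it The Gauss-Bonnet-Chern mass for graphic manifolds}, arXiv:1304.6561.

\bibitem{LN1} Y. Y. Li and L. Nguyen, {\it A generalized mass involving higher order symmetric function of the curvature tensor}, arXiv:1211.3676.

\bibitem{LN2} Y. Y. Li and L. Nguyen, {\it Existence and uniqueness of Green's functions to nonlinear Yamabe problems}, arXiv:2001.00993.

\bibitem{Ma} V. Maz'ya, {\it Sobolev spaces with applications to elliptic partial differential equations}, 2nd ed., Springer, 2011.

\bibitem{MV} H. Mirandola and F. Vit\'orio, {\it The positive mass theorem and Penrose inequality for graphical manifolds}, arXiv:1304.3504.

\bibitem{Re} R. C. Reilly, {\it Applications of the Hessian operator in a Riemannian manifold}, Indiana Univ. Math. J. \textbf{26} (1977), 459-472.

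\bibitem{SY} R. Schoen and S.-T. Yau, {\it On the proof of the positive mass conjecture in general relativity}, Comm. Math. Phys. \textbf{65} (1979), 45-76.

\bibitem{Ta} G. Talenti, {\it Nonlinear elliptic equations, rearrangements of functions and Orlicz spaces}, Ann. Mat. Pura Appl. (4) \textbf{120} (1979), 159-184.

\bibitem{Tr} N. S. Trudinger, {\it On the Dirichlet problem for Hessian equations}, Acta Math. \textbf{175} (1995), 151-164.

\bibitem{TW} N. S. Trudinger and X.-J. Wang, {\it Hessian measures II}, Ann. of Math. (2) \textbf{150} (1999), 579-604.

\bibitem{Vi} J. Viaclovsky, {\it Conformal geometry, contact geometry, and the calculus of variations}, Duke Math. J. \textbf{101} (2000), 283-316.

\bibitem{WW} G. Wang and W. Wei, {\it A new boundary mass for asymptotically flat half-manifolds}, arXiv:2606.23378.

\bibitem{Wi} E. Witten, {\it A new proof of the positive energy theorem}, Comm. Math. Phys. \textbf{80} (1981), 381-402.

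\end{thebibliography}

\end{document}
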